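\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=16cm,textheight=21cm,heightrounded]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Elliptic equations with finitely many coefficient matrices]{Gradient estimates for elliptic equations with finitely many coefficient matrices, with an application to the Bellman equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

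\begin{document}

\begin{abstract}
We determine for which $N$ and $k$ an interior gradient estimate holds for all nondivergence elliptic equations in $\R^N$ whose measurable coefficient matrix takes at most $k$ values. Besides the classical cases $N=2$ and $k=1$, there is exactly one more: $N=3$ and $k=2$. In this case solutions are of class $C^{1,\alpha}$, whatever the size of the jump and the shape of the two phases. With three diagonal matrices in $\R^3$, the H\"older exponent of solutions can be arbitrarily small. As an application, we obtain a Liouville-type theorem for symmetric solutions of the Bellman equation with two operators in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of the equation
\begin{equation}\label{eq}
\tr\big(a(x)D^2u\big)=0 \quad \text{in $B_1\subset\R^N$}, \qquad \lambda\,\Id\le a(x)\le\Lambda\,\Id,
\end{equation}
with $a$ symmetric and merely measurable, depends strongly on the dimension. Here $B_r(x_0)$ is the open ball of radius $r$ about $x_0$, and $B_r=B_r(0)$. For $N=2$, the theorems of Morrey \cite{Mo} and Nirenberg \cite{Ni} give an interior $C^{1,\alpha}$ estimate. For $N\ge3$ one has the $C^{0,\alpha}$ estimate of Krylov and Safonov \cite{KS}, and Safonov \cite{Sa} showed that, already in $\R^3$, the exponent can be arbitrarily small. Recently, Le, Sun and Tran \cite{LST} constructed three-dimensional solutions of unbounded variation.

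Better estimates for discontinuous coefficients in dimension $N\ge3$ are known under assumptions of two kinds. One can ask that the eigenvalues of $a$ be close to each other, as in the work of Cordes \cite{Co}. Or one can restrict the way in which $a$ depends on $x$: this is the case for coefficients which are measurable in only one or two variables \cite{KK,DK}, and for composite materials with regular interfaces \cite{DX}.

In this paper we consider a medium made of $k$ homogeneous materials, with arbitrary anisotropies, mixed in an arbitrary measurable way. We ask for which $N$ and $k$ the following statement is true.
\begin{itemize}
\item[(G)] For all positive definite symmetric $N\times N$ matrices $A_1,\dots,A_k$ there exists $C>0$ such that
\[
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}
\]
whenever $a:B_1\to\{A_1,\dots,A_k\}$ is measurable and $u\in W^{2,N}_{\loc}(B_1)$ solves \eqref{eq} almost everywhere.
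\end{itemize}
The statement holds for $k=1$ and for $N=2$. In $\R^4$, Fern\'andez-Real \cite[Corollary 2.5]{FR} recently found, for each $\sigma\in(0,1)$, a $\sigma$-homogeneous function which is $C^1$ away from the origin and solves two different constant coefficient equations in two complementary cones. So two materials suffice to create a singularity when $N\ge4$. This leaves dimension three, where the constructions in \cite{Sa,LST} do not aim at limiting the number of values of $a$. To our knowledge, neither the case of two matrices nor that of three was decided. We give the complete answer.

\begin{theorem}\label{thm: class}
Let $N\ge2$ and $k\ge1$. Then \emph{(G)} holds if and only if $N=2$, or $k=1$, or $(N,k)=(3,2)$.
\end{theorem}

Both halves of the three-dimensional result hold in a stronger form. The positive one allows for continuous matrices and a right hand side, and requires no a priori differentiability.

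\begin{theorem}\label{thm: two}
Let $0<\lambda\le\Lambda$. There exists $\alpha_0\in(0,1)$, depending only on $\lambda$ and $\Lambda$, with the following property. Let $A_1(x)$ and $A_2(x)$ be symmetric $3\times3$ matrices, continuous in $\overline{B_1}\subset\R^3$, with eigenvalues in $[\lambda,\Lambda]$. Let $K\ge0$, and let $u\in C(B_1)$ be a bounded viscosity solution of
\begin{equation}\label{ineq}
\min_{i=1,2}\tr\big(A_i(x)D^2u\big)\le K, \qquad \max_{i=1,2}\tr\big(A_i(x)D^2u\big)\ge -K \qquad\text{in $B_1$}.
\end{equation}
Then, for every $\alpha\in(0,\alpha_0)$,
\[
\|u\|_{C^{1,\alpha}(\overline{B_{1/2}})}\le C\big(\|u\|_{L^\infty(B_1)}+K\big),
\]
where $C$ depends only on $\lambda$, $\Lambda$, $\alpha$ and the modulus of continuity of $A_1$ and $A_2$.
\end{theorem}

For instance, suppose that $u\in W^{2,3}_{\loc}(B_1)$ solves $\tr(A_1D^2u)=f$ in a measurable set $E$ and $\tr(A_2D^2u)=f$ in $B_1\setminus E$, with $|f|\le K$. Then \eqref{ineq} holds by the Bony--Lions maximum principle \cite{Li}, and we obtain an estimate which is independent of $E$. In particular $E$ may depend on the solution, as it does in free transmission problems \cite{PS}.

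The proof rests on an algebraic feature of dimension three: two positive definite quadratic forms are always proportional on some plane. In suitable coordinates, all the discontinuities of $a$ are then confined to the first row and column. As a consequence $\pa_1u$ solves an equation in divergence form, to which the De Giorgi--Nash theorem applies. This last step is classical in two variables \cite[Section 13.2]{GT}, and a related device is used in \cite{Do} for partially BMO coefficients.

The addition of a third matrix destroys every H\"older estimate with a fixed exponent.

\begin{theorem}\label{thm: three}
For every $\beta\in(0,1)$ there exists $\eps>0$ such that the following holds for the diagonal $3\times3$ matrices
\begin{equation}\label{def Ai}
A_i=e_i\otimes e_i+\eps\,\Id, \qquad i=1,2,3.
\end{equation}
There are measurable maps $a_n:B_1\to\{A_1,A_2,A_3\}$, and functions $u_n$ belonging to $W^{2,p}_{\loc}(B_1)$ for every $p<\infty$, such that
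\[
|u_n|\le1, \qquad \tr(a_nD^2u_n)=0 \quad\text{a.e.\ in $B_1$},
\]
and $u_n$ converges locally uniformly to a function which is not $\beta$-H\"older continuous in any neighborhood of the origin.
\end{theorem}

The solutions are obtained by solving a double obstacle problem between two explicit functions. In the limit they are positive along a half great circle, and negative along a second half great circle interlocked with the first. This configuration, with a different stretching of the variables around each arc, was used by Soave and Terracini \cite[Section 3.3]{ST}, who attribute the idea to De Silva, to build disjointly supported functions of sublinear growth which solve two different equations. Theorem \ref{thm: two} shows that the difference of such a pair can never satisfy \eqref{ineq} near the origin. Theorem \ref{thm: three} shows that a third operator removes the obstruction.

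\medskip

\noindent\textbf{Application to the Bellman equation.} Let $A_1$ and $A_2$ be constant, and consider
\begin{equation}\label{bell}
\max\big\{\tr(A_1D^2v),\,\tr(A_2D^2v)\big\}=0.
\end{equation}
Solutions are $C^{2,\alpha}$ in every dimension \cite{BE}. They are $C^{2,1}$ in the plane, by a theorem of Caffarelli, De Silva and Savin \cite{CDS}. In $\R^4$ there are homogeneous solutions of any degree in $(2,3)$, for suitable diagonal matrices \cite{FR}, and these solutions are even in every variable. We show that there is no such example in $\R^3$. After a linear change of variables, we can always suppose that
\begin{equation}\label{normal}
A_1=\Id,\qquad A_2=\diag(\lambda_1,\lambda_2,\lambda_3),\qquad 0<\lambda_1\le\lambda_2\le\lambda_3.
\end{equation}

\begin{theorem}\label{thm: liou}
Assume \eqref{normal}, and let $v$ be a viscosity solution of \eqref{bell} in $\R^3$. If $v$ is even in $x_2$, and $v(x)=o(|x|^3)$ as $|x|\to\infty$, then $v$ is a polynomial of degree at most $2$.
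\end{theorem}

\begin{remark}
We are not able to remove the symmetry assumption. Thus the question whether every solution of \eqref{bell} in dimension three is $C^{2,1}$, left open in \cite{FR}, is not settled here.
\end{remark}

\noindent\textbf{Structure of the paper.} Section \ref{sec: two} contains the proof of Theorem \ref{thm: two}. In Section \ref{sec: ex} we construct the counterexamples, and prove Theorems \ref{thm: three} and \ref{thm: class}. Theorem \ref{thm: liou} is proved in Section \ref{sec: liou}.

\section{Gradient estimates for two matrices}\label{sec: two}

We collect some notation and terminology.
\begin{itemize}
\item Given constant positive definite symmetric matrices $A_i$, we write $L_iu=\tr(A_iD^2u)$.
\item $\nabla'$ and $\Delta'$ are the gradient and the Laplacian in the variables $x_2,\dots,x_N$.
\item A function $\varphi$ on a ball is \emph{semiconvex} if $\varphi+C|x|^2$ is convex for some $C$, and \emph{semiconcave} if $-\varphi$ is semiconvex.
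\item A function $g$ \emph{touches $\varphi$ from below} at $x_0$ if $g$ is $C^2$ near $x_0$, $g\le\varphi$ near $x_0$, and $g(x_0)=\varphi(x_0)$. Touching from above is defined in the same way.
\end{itemize}

\subsection{Equations with one measurable row}

The basic estimate is valid in any dimension.

\begin{proposition}\label{prop: row}
Let $N\ge2$, let $a$ be as in \eqref{eq}, and suppose that
\begin{equation}\label{row}
a_{ij}\equiv\delta_{ij}\qquad\text{for } i,j\ge2.
\end{equation}
There exist $\alpha_0\in(0,1)$ and $C>0$, depending only on $N,\lambda,\Lambda$, such that every $u\in H^2_{\loc}(B_1)\cap L^2(B_1)$ solving \eqref{eq} almost everywhere satisfies
\[
\|u\|_{C^{1,\alpha_0}(\overline{B_{1/2}})}\le C\|u\|_{L^2(B_1)}.
\]
\end{proposition}

\begin{proof}
We normalize $\|u\|_{L^2(B_1)}=1$. Let $\zeta=\pa_1u$ and $b=(a_{11},2a_{12},\dots,2a_{1N})$. The equation reads
\begin{equation}\label{eq row}
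\Delta'u+\langle b,\nabla\zeta\rangle=0,
\end{equation}
and in particular
\begin{equation}\label{lap}
|\Delta u|\le C|\nabla\zeta|\qquad\text{a.e.\ in $B_1$}.
\end{equation}
We multiply \eqref{eq row} by $\pa_1\phi$, with $\phi\in C_c^\infty(B_1)$. Since $\int\pa_{jj}u\,\pa_1\phi=\int\pa_j\zeta\,\pa_j\phi$, we find
\begin{equation}\label{div}
\int_{B_1}\langle\nabla'\zeta,\nabla'\phi\rangle+\langle b,\nabla\zeta\rangle\,\pa_1\phi=0.
\end{equation}
This is an equation in divergence form for $\zeta\in H^1_{\loc}(B_1)$. Its coefficients are bounded and in general not symmetric. It is uniformly elliptic, because
\[
|\xi'|^2+\langle b,\xi\rangle\xi_1=\langle a\xi,\xi\rangle\ge\lambda|\xi|^2.
\]

We first bound $u$ in $H^2$. Let $7/8\le s<t\le15/16$. The interior $H^2$ estimate for the Laplacian, \eqref{lap}, and the Caccioppoli inequality for \eqref{div} give
\[
\|D^2u\|_{L^2(B_s)}\le\frac{C}{t-s}\|\nabla u\|_{L^2(B_t)}+\frac{C}{(t-s)^2}\le\frac12\|D^2u\|_{L^2(B_t)}+\frac{C}{(t-s)^2},
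\]
where in the last step we interpolated $\nabla u$ between $u$ and $D^2u$. By the absorption lemma \cite[Chapter V, Lemma 3.1]{Gi}, we infer that $\|u\|_{H^2(B_{7/8})}\le C$.

The De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}, which does not require symmetry, now yields $\|\zeta\|_{C^{0,\alpha_0}(B_{3/4})}\le C$ for some $\alpha_0\in(0,1)$. Let $x_0\in B_{5/8}$ and $r\le1/16$. Using \eqref{lap} and the Caccioppoli inequality for $\zeta-\zeta(x_0)$, we obtain
\begin{equation}\label{morrey}
\int_{B_r(x_0)}|\Delta u|^2\le C\int_{B_r(x_0)}|\nabla\zeta|^2\le Cr^{N-2+2\alpha_0}.
\end{equation}

It remains to pass from $\Delta u$ to the full Hessian. Let $w$ be the Newtonian potential of $\chi_{B_r(x_0)}\Delta u$. Then $\|D^2w\|_{L^2(\R^N)}=\|\Delta u\|_{L^2(B_r(x_0))}$, and the entries of $D^2(u-w)$ are harmonic in $B_r(x_0)$. Hence \eqref{morrey} implies
\[
\int_{B_\rho(x_0)}|D^2u|^2\le C\Big(\frac\rho r\Big)^N\int_{B_r(x_0)}|D^2u|^2+Cr^{N-2+2\alpha_0}\qquad\text{for }0<\rho\le r\le\frac1{16}.
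\]
Since $N-2+2\alpha_0<N$, the iteration lemma \cite[Chapter III, Lemma 2.1]{Gi} gives $\int_{B_\rho(x_0)}|D^2u|^2\le C\rho^{N-2+2\alpha_0}$. We conclude by applying Morrey's Dirichlet growth theorem to $\nabla u$.
\end{proof}

The next lemma is the only point of the proof of Theorem \ref{thm: two} where the dimension matters.

\begin{lemma}\label{lem: alg}
Let $A_1,A_2$ be symmetric $3\times3$ matrices with eigenvalues in $[\lambda,\Lambda]$. There exist $c\in[\lambda/\Lambda,\Lambda/\lambda]$ and an invertible matrix $T$ such that $TA_1T^t=\Id$ and $c^{-1}TA_2T^t$ satisfies \eqref{row}.
\end{lemma}

\begin{proof}
By simultaneous diagonalization we can assume \eqref{normal}, with $\lambda_j\in[\lambda/\Lambda,\Lambda/\lambda]$. Let $c=\lambda_2$. The quadratic form
\[
\langle(A_2-c\,\Id)\xi,\xi\rangle=(\lambda_3-\lambda_2)\xi_3^2-(\lambda_2-\lambda_1)\xi_1^2
\]
vanishes at some unit vector $e$ of the $(\xi_1,\xi_3)$-plane. A rotation of this plane brings $e$ to $e_3$, and after this rotation
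\begin{equation}\label{form}
A_1=\Id,\qquad c^{-1}A_2=\begin{pmatrix} *&0&*\\0&1&0\\ *&0&1\end{pmatrix}.
\end{equation}
Both matrices satisfy \eqref{row}.
\end{proof}

\begin{lemma}\label{lem: strong}
Let $A_1,A_2$ be as in Lemma \ref{lem: alg}. There exist $\alpha_0\in(0,1)$ and $C>0$, depending only on $\lambda$ and $\Lambda$, such that every bounded $u\in H^2_{\loc}(B_{3/4})$ with
\begin{equation}\label{hom}
\min\{L_1u,L_2u\}\le0\le\max\{L_1u,L_2u\}
\end{equation}
almost everywhere satisfies $\|u\|_{C^{1,\alpha_0}(\overline{B_{1/2}})}\le C\|u\|_{L^\infty(B_{3/4})}$.
\end{lemma}

\begin{proof}
Condition \eqref{hom} is not affected if $A_2$ is divided by $c$. Therefore there is a measurable $\theta:B_{3/4}\to[0,1]$ such that $u$ solves the equation with coefficients $a=\theta A_1+(1-\theta)c^{-1}A_2$. In the variables $y=Tx$ the coefficient matrix becomes $TaT^t$, which satisfies \eqref{row} and has eigenvalues in $[\lambda/\Lambda,\Lambda/\lambda]$. The norms of $T$ and $T^{-1}$ are controlled by $\lambda$ and $\Lambda$, because $TA_1T^t=\Id$. The estimate follows from Proposition \ref{prop: row}, by scaling and covering.
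\end{proof}

\subsection{Viscosity solutions}

To remove the assumption $u\in H^2_{\loc}$, we approximate viscosity solutions by strong ones, in the spirit of Jensen \cite{Je}. We use the following standard fact on the double obstacle problem, which will also be needed in Section \ref{sec: ex}. We recall its proof, by the bounded penalization of Lewy and Stampacchia.

\begin{lemma}\label{lem: obst}
Let $L$ be an elliptic operator of the form $\tr(AD^2\,\cdot\,)$, with $A$ constant, and let $B\subset\R^N$ be a ball. Let $\varphi$ be semiconvex and $\psi$ be semiconcave in a larger concentric ball, with $\varphi<\psi$ in $\overline B$. Then there exists $w$, belonging to $W^{2,p}_{\loc}(B)$ for every $p<\infty$, such that
\[
\varphi\le w\le\psi,\qquad Lw\le0\quad\text{a.e.\ in }\{w<\psi\},\qquad Lw\ge0\quad\text{a.e.\ in }\{w>\varphi\}.
\]
\end{lemma}

\begin{proof}
By mollification we find smooth functions $\varphi_n<\psi_n$, converging to $\varphi$ and $\psi$ uniformly in $\overline B$, such that $L\varphi_n>-M$ and $L\psi_n<M$ for some $M>0$ independent of $n$. Let $\theta_n:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/n,+\infty)$. The problem
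\[
Lw_n=M\theta_n(w_n-\psi_n)-M\theta_n(\varphi_n-w_n)\quad\text{in }B,\qquad w_n=\varphi_n\quad\text{on }\pa B
\]
has a bounded right hand side, and hence a classical solution by the Schauder fixed point theorem. Wherever $\varphi_n-w_n>1/n$ we have $L(\varphi_n-w_n)>0$, so that $\varphi_n-w_n$ cannot have a maximum there. Thus $w_n\ge\varphi_n-1/n$, and similarly $w_n\le\psi_n+1/n$.

Since $|Lw_n|\le M$, a subsequence converges to some $w$ locally uniformly, and weakly in $W^{2,p}_{\loc}(B)$ for every $p<\infty$. On a compact subset of $\{w<\psi\}$ we have $w_n<\psi_n$ for $n$ large, and so $Lw_n\le0$. The last inequality is obtained in the same way.
\end{proof}

\begin{proposition}\label{prop: visc}
Let $A_1,A_2$, $\alpha_0$ and $C$ be as in Lemma \ref{lem: strong}. If $u\in C(B_1)$ is bounded and satisfies the two inequalities \eqref{hom} in the viscosity sense, then $\|u\|_{C^{1,\alpha_0}(\overline{B_{1/2}})}\le C\|u\|_{L^\infty(B_1)}$.
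\end{proposition}

\begin{proof}
Let $u^\eps$ and $u_\eps$ be the sup- and inf-convolutions of $u$ (see \cite[Section 5.1]{CC}). They are respectively semiconvex and semiconcave, and they converge to $u$ uniformly in $\overline{B_{7/8}}$. As the operators have constant coefficients, for $\eps$ small
\[
\max_iL_iu^\eps\ge0,\qquad\min_iL_iu_\eps\le0\qquad\text{a.e.\ in }B_{7/8},
\]
where the Hessians are the pointwise ones given by Alexandrov's theorem. We choose $\delta_\eps\to0^+$ so that
\[
\varphi:=u^\eps-\delta_\eps<u_\eps+\delta_\eps=:\psi\qquad\text{in }\overline{B_{3/4}},
\]
and we let $w=w_\eps$ be given by Lemma \ref{lem: obst}, with $L=L_1$ and $B=B_{3/4}$.

We claim that $w$ satisfies \eqref{hom} almost everywhere. In $\{\varphi<w<\psi\}$ this holds because $L_1w=0$. At almost every point of $\{w=\varphi\}$ we have $L_1w\le0$, and both $w$ and $\varphi$ have a second order Taylor expansion. Since $w-\varphi$ has a minimum at such a point, $D^2w\ge D^2\varphi$ there, and hence $\max_iL_iw\ge0$. The set $\{w=\psi\}$ is treated symmetrically, and the claim follows.

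Lemma \ref{lem: strong} then applies to $w_\eps$. Since $w_\eps\to u$ uniformly in $B_{3/4}$, the estimate passes to the limit.
\end{proof}

Variable matrices and right hand sides can now be handled by Caffarelli's perturbation method \cite{Ca}.

\begin{proof}[Proof of Theorem \ref{thm: two}]
Let $\alpha_0$ and $C_0$ be the exponent and the constant in Proposition \ref{prop: visc}. Given $\alpha<\alpha_0$, we fix $\rho\in(0,1/2)$ such that $C_0\rho^{1+\alpha_0}\le\rho^{1+\alpha}/2$. We claim that there exists $\delta>0$, depending only on $\lambda,\Lambda,\alpha$, with the following property: if $u$ satisfies \eqref{ineq} and
\begin{equation}\label{small}
|u|\le1,\qquad K\le\delta,\qquad|A_i(x)-A_i(0)|\le\delta\qquad\text{in }B_1,
\end{equation}
then $|u-\ell|\le\rho^{1+\alpha}$ in $B_\rho$ for some affine function $\ell$ with $|\ell(0)|+|\nabla\ell|\le C_0$.

Suppose that this fails for $\delta=1/n$, with functions $u_n$ and matrices $A_{i,n}$. The inequalities \eqref{ineq} imply the corresponding ones for the Pucci extremal operators, so that $\{u_n\}$ is locally equicontinuous by the Krylov--Safonov estimate \cite[Proposition 4.10]{CC}. Along a subsequence $u_n\to\bar u$ locally uniformly, and $A_{i,n}$ converges uniformly to a constant matrix $\bar A_i$. By stability, $\bar u$ is a viscosity solution of \eqref{hom} for the pair $\bar A_1,\bar A_2$. By Proposition \ref{prop: visc}, its first order Taylor polynomial $\ell$ at $0$ satisfies $|\bar u-\ell|\le\rho^{1+\alpha}/2$ in $B_\rho$. For $n$ large this is a contradiction, and the claim is proved.

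If $u$ satisfies \eqref{ineq} and \eqref{small}, so does $\rho^{-1-\alpha}(u-\ell)(\rho x)$, with matrices $A_i(\rho x)$ and constant $\rho^{1-\alpha}K$. Iterating, we find affine functions $\ell_j$ such that
\[
|u-\ell_j|\le\rho^{j(1+\alpha)}\quad\text{in }B_{\rho^j},\qquad|(\ell_{j+1}-\ell_j)(0)|+\rho^j|\nabla(\ell_{j+1}-\ell_j)|\le C_0\rho^{j(1+\alpha)}.
\]
They converge to an affine function $\ell_\infty$, with bounded coefficients, such that $|u-\ell_\infty|\le C|x|^{1+\alpha}$ in $B_1$.

In general, we take $r_0\in(0,1/2)$ so small that the oscillation of each $A_i$ on balls of radius $r_0$ is at most $\delta$. For every $x_0\in\overline{B_{1/2}}$, the previous argument applies to $u(x_0+r_0x)/(\|u\|_{L^\infty(B_1)}+K/\delta)$. This gives a pointwise $C^{1,\alpha}$ expansion at $x_0$ with uniform constants, and hence the desired estimate.
\end{proof}

\begin{remark}
For constant matrices the same proof works in $\R^N$, provided that the eigenvalues $\lambda_1\le\dots\le\lambda_N$ of $A_1^{-1}A_2$ satisfy $\lambda_2=\lambda_{N-1}$. Indeed, the form associated with $A_2-\lambda_2A_1$ then vanishes on a hyperplane. For $N=3$ the condition is empty.
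\end{remark}

\section{Counterexamples}\label{sec: ex}

\subsection{From ordered barriers to exact solutions}

The following lemma reduces the construction of solutions to that of a subsolution of $\max_iL_i$ lying below a supersolution of $\min_iL_i$. The resulting coefficients take values in the given finite set, and not only in its convex hull.

\begin{lemma}\label{lem: real}
Let $A_1,\dots,A_k$ be positive definite symmetric $N\times N$ matrices, and let $\varphi,\psi\in C(\R^N)$, with $\varphi<\psi$ in $\overline{B_1}$. Suppose that at every $x_0\in\overline{B_1}$:
\begin{itemize}
\item[($i$)] $\varphi$ is touched from below by a function $g$ with $\max_iL_ig(x_0)>0$;
\item[($ii$)] $\psi$ is touched from above by a function $h$ with $\min_iL_ih(x_0)<0$.
\end{itemize}
Then there exist a measurable $a:B_1\to\{A_1,\dots,A_k\}$ and a function $u$, belonging to $W^{2,p}_{\loc}(B_1)$ for every $p<\infty$, such that $\varphi\le u\le\psi$ and $\tr(aD^2u)=0$ a.e.\ in $B_1$.
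\end{lemma}

\begin{proof}
Let $m=\min_{\overline{B_1}}(\psi-\varphi)>0$. We call a polynomial $Q$ of degree at most $2$ \emph{exact} if $L_iQ=0$ for some $i$. We first replace $\varphi$ and $\psi$ by obstacles made of exact polynomials.

Fix $x_0\in\overline{B_1}$, and let $P$ be the second order Taylor polynomial at $x_0$ of the function $g$ in ($i$). By continuity, there is $t>0$ such that $\max_iL_i(P-t|x-x_0|^2)=0$. In a small closed ball $\overline D$ centered at $x_0$ we have
\[
P-t|x-x_0|^2\le\varphi-\frac t2|x-x_0|^2.
\]
Thus, for $\delta>0$ small, the exact polynomial $Q=P-t|x-x_0|^2+\delta$ satisfies
\[
Q(x_0)>\varphi(x_0),\qquad Q<\varphi\quad\text{on }\pa D,\qquad Q<\varphi+\frac m2\quad\text{in }D.
\]
By compactness, we can select finitely many such pairs $(Q_j,D_j)$ so that the open set $U=\bigcup_j\{x\in D_j:Q_j(x)>\varphi(x)\}$ contains $\overline{B_1}$. For $x\in U$ we define
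\[
\tilde\varphi(x)=\max\{Q_j(x):\ x\in D_j\},\qquad\text{so that}\qquad\varphi<\tilde\varphi<\varphi+\frac m2.
\]
Near a point of $U\cap\pa D_j$ we have $Q_j<\varphi<\tilde\varphi$, and the index $j$ does not contribute to the maximum. Therefore $\tilde\varphi$ is locally the maximum of a fixed subfamily of the $Q_j$. In particular, it is semiconvex in a ball slightly larger than $B_1$. In the same way, ($ii$) provides a semiconcave function $\tilde\psi$, locally the minimum of exact polynomials from a finite family, with $\psi-m/2<\tilde\psi<\psi$. Notice that $\tilde\varphi<\tilde\psi$ in $\overline{B_1}$.

Let $u$ be given by Lemma \ref{lem: obst}, with $L=L_1$ and obstacles $\tilde\varphi,\tilde\psi$. Outside the contact set $L_1u=0$ almost everywhere. The contact set is covered by finitely many sets $\{u=Q\}$ with $Q$ exact, and $D^2u=D^2Q$ almost everywhere on each of them, by \cite[Lemma 7.7]{GT} applied twice. Hence for almost every $x$ there is an index $i$ with $L_iu(x)=0$. We set $a(x)=A_i$ for the smallest such index.
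\end{proof}

\subsection{Three matrices in dimension $N=3$}

The barriers are built from a function of two variables $(s,y)$. We write $r=(s^2+y^2)^{1/2}$.

\begin{lemma}\label{lem: f}
Let $\alpha\in(0,1)$. There exist a continuous function $f:\R^2\to\R$, positively homogeneous of degree $\alpha$, and constants $c_1,C_1,M_1>0$ such that:
\begin{itemize}
\item[($i$)] $f$ is even in $s$ and non-decreasing in $|s|$, and $f\ge r^\alpha$ for $y\ge0$;
\item[($ii$)] $f(s,y)+f(s,-y)\le M_1|s|^\alpha$;
\item[($iii$)] at every point other than the origin, $f$ is touched from below by a function $g$ which satisfies, at that point,
\[
\max\{\pa_{ss}g,\pa_{yy}g\}\ge c_1r^{\alpha-2},\qquad|D^2g|\le C_1r^{\alpha-2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa>1$ be so large that $3\kappa^{\alpha-1}<\alpha$, and set
\[
f_+=r^\alpha+\alpha^2yr^{\alpha-1},\qquad f_-=(1+3\kappa^\alpha)|s|^\alpha-3(\kappa|s|-y)^\alpha,\qquad f_0=-2|y|^\alpha.
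\]
We define
\[
f=f_+\quad\text{for }y\ge0,\qquad f=\max\{f_-,f_0\}\quad\text{for }y<0.
\]
On $\{y=0\}$ we have $f_+=f_-=|s|^\alpha\ge f_0$, so that $f$ is continuous. For $s>0$,
\[
\pa_sf_+=\alpha sr^{\alpha-2}\Big(1-\alpha(1-\alpha)\frac yr\Big)>0,\qquad\text{and}\qquad\pa_sf_-\ge\alpha s^{\alpha-1}>0\quad\text{if }y\le0.
\]
This gives ($i$).

Next, $f(0,1)+f(0,-1)=(1+\alpha^2)-2<0$. Thus the left hand side of ($ii$) is non-positive in a cone $\{|s|\le c|y|\}$. Outside this cone $r\le C|s|$, and ($ii$) follows by homogeneity.

It suffices to check ($iii$) at the points with $r=1$. If $y\ge0$, we take $g=f_+$. This function touches $f$ from below also when $y=0$. Indeed, near $(\pm1,0)$ the difference $f_--f_+$ is smooth and vanishes on $\{y=0\}$, where
\[
\pa_y(f_--f_+)=\alpha\,(3\kappa^{\alpha-1}-\alpha)\,|s|^{\alpha-1}<0;
\]
hence $f\ge f_->f_+$ at the nearby points with $y<0$. The Hessian of $f_+$ is bounded on the unit circle, and there
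\[
\pa_{ss}f_++\pa_{yy}f_+=\alpha^2\big(1-(1-\alpha^2)y\big)\ge\alpha^4.
\]
If $y<0$, we take as $g$ one of the functions $f_-,f_0$ which attains the maximum. Since $f_-(0,-1)=-3<f_0(0,-1)$, the function $f_-$ is used only where $|s|$ is bounded away from $0$. Since $f_0(\pm1,0)=0<f_-(\pm1,0)$, the function $f_0$ is used only where $|y|$ is bounded away from $0$. So $g$ is smooth near the point, with a uniform bound on $D^2g$. Finally,
\[
\pa_{yy}f_-\ge3\alpha(1-\alpha)(\kappa+1)^{\alpha-2},\qquad\pa_{yy}f_0\ge2\alpha(1-\alpha)
\]
at the points under consideration, and ($iii$) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: three}]
We fix $\alpha\in(0,\beta)$, and take $f$ from Lemma \ref{lem: f}. Let $M=3(M_1+1)$, and let $\eta\in(0,1)$ be so small that
\begin{equation}\label{eta}
M\eta^\alpha\le\min\Big\{\frac{c_1}6,\frac12\Big\}.
\end{equation}
For $\tau\in[0,1]$ we define
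\[
s(x)=|x_1|+|x_3|+\tau,\qquad H(x)=\big(\eta^2(x_1^2+x_2^2)+x_3^2+\tau^2\big)^{\alpha/2},\qquad x^*=(x_3,-x_2,x_1),
\]
and
\[
\varphi_\tau(x)=f(s(x),x_2)-MH(x),\qquad\psi_\tau(x)=-\varphi_\tau(x^*).
\]
We show that for $\tau>0$ these functions satisfy the assumptions of Lemma \ref{lem: real} for the matrices \eqref{def Ai}, with $\eps$ independent of $\tau$.

We start with the ordering. We have $s(x^*)=s(x)$. Moreover $H(x)+H(x^*)\ge(s(x)/3)^\alpha$, because one of the numbers $|x_1|,|x_3|,\tau$ is at least $s(x)/3$. By Lemma \ref{lem: f}-($ii$),
\[
\psi_\tau(x)-\varphi_\tau(x)\ge\Big(\frac M3-M_1\Big)s(x)^\alpha\ge\tau^\alpha>0.
\]

Now we fix $\bar x\in\R^3$, and let $R=(|\bar x|^2+\tau^2)^{1/2}$. The point $(s(\bar x),\bar x_2)$ has norm between $R$ and $\sqrt3R$. Let $g$ be the function given by Lemma \ref{lem: f}-($iii$) at this point, and choose signs $\sigma_1,\sigma_3\in\{\pm1\}$ with $\sigma_j\bar x_j=|\bar x_j|$. By Lemma \ref{lem: f}-($i$),
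\[
f(s(x),x_2)\ge f(\sigma_1x_1+\sigma_3x_3+\tau,x_2)\ge g(\sigma_1x_1+\sigma_3x_3+\tau,x_2)=:G(x)
\]
near $\bar x$, with equality at $\bar x$. Thus $\Phi=G-MH$ touches $\varphi_\tau$ from below at $\bar x$. At this point
\[
\max\{\pa_{11}G,\pa_{22}G\}\ge\frac{c_1}3R^{\alpha-2}.
\]
The term $H$ varies slowly in the directions $e_1$ and $e_2$. Indeed, $H(\bar x)^{2/\alpha}\ge\eta^2R^2$, and so
\[
\pa_{jj}H(\bar x)\le\alpha\eta^2(\eta^2R^2)^{\frac\alpha2-1}\le\eta^\alpha R^{\alpha-2}\qquad\text{for }j=1,2.
\]
Recalling \eqref{eta}, we obtain
\[
\max\{\pa_{11}\Phi(\bar x),\pa_{22}\Phi(\bar x)\}\ge\frac{c_1}6R^{\alpha-2},\qquad|\Delta\Phi(\bar x)|\le C_2R^{\alpha-2},
\]
where $C_2$ depends on $\alpha$, $C_1$, $M$ and $\eta$, but not on $\bar x$ or $\tau$. We fix $\eps<c_1/(6C_2)$. Since $L_i=\pa_{ii}+\eps\Delta$, it follows that $\max\{L_1\Phi(\bar x),L_2\Phi(\bar x)\}>0$. This is assumption ($i$) of Lemma \ref{lem: real}. The map $x\mapsto x^*$ exchanges $L_1$ with $L_3$ and preserves $L_2$, so that assumption ($ii$) holds as well.

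Taking $\tau=1/n$, we obtain coefficients $a_n$ with values in $\{A_1,A_2,A_3\}$, and solutions $u_n$ with $\varphi_{1/n}\le u_n\le\psi_{1/n}$. These are uniformly bounded in $B_1$. By the Krylov--Safonov estimate, a subsequence converges locally uniformly to a function $u$, and $\varphi_0\le u\le\psi_0$. For $0<t<1$, by Lemma \ref{lem: f}-($i$) and \eqref{eta},
\[
u(te_2)-u(-te_2)\ge\varphi_0(te_2)-\psi_0(-te_2)=2\varphi_0(te_2)\ge2(1-M\eta^\alpha)t^\alpha\ge t^\alpha.
\]
As $\alpha<\beta$, the function $u$ is not $\beta$-H\"older continuous near the origin. Dividing the $u_n$ by a constant, we also have $|u_n|\le1$.
\end{proof}

\subsection{Two matrices in dimension $N=4$, and conclusion}

The existence of singular solutions in this case is due to Fern\'andez-Real \cite{FR}. Since (G) concerns solutions in $W^{2,N}_{\loc}$, we give a short construction within that class, using the same type of operators. We denote the points of $\R^4$ by $(x,y)\in\R^2\times\R^2$.

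\begin{lemma}\label{lem: four}
For every $\beta\in(0,1)$ there exists $\eps>0$ such that the conclusion of Theorem \ref{thm: three} holds in $\R^4$ for the two operators $L_1=\Delta_x+\eps\Delta_y$ and $L_2=\eps\Delta_x+\Delta_y$.
\end{lemma}

\begin{proof}
Let $\alpha\in(0,\beta)$, and let $\eta>0$ satisfy $4\eta^\alpha\le\alpha$. For $\tau\in[0,1]$ we set
\[
U_\tau=\big(|x|^2+\eta^2|y|^2+\tau^2\big)^{\alpha/2}-\big(\eta^2|x|^2+|y|^2+\tau^2\big)^{\alpha/2},\qquad R=\big(|x|^2+|y|^2+\tau^2\big)^{1/2}.
\]
Let $\tau>0$. The Laplacian in $x$ of the first power is at least $\alpha^2R^{\alpha-2}$, and that of the second power is at most $2\alpha\eta^\alpha R^{\alpha-2}$. Using also the symmetry between $x$ and $y$, we find
\[
\Delta_xU_\tau\ge\frac{\alpha^2}2R^{\alpha-2},\qquad\Delta_yU_\tau\le-\frac{\alpha^2}2R^{\alpha-2},\qquad|D^2U_\tau|\le C(\alpha,\eta)R^{\alpha-2}.
\]
Hence $L_1U_\tau>0>L_2U_\tau$ for some $\eps>0$ independent of $\tau$, and Lemma \ref{lem: real} applies with $\varphi=U_\tau-\tau$ and $\psi=U_\tau+\tau$. As $\tau\to0^+$, the corresponding solutions converge uniformly to $U_0$, which is $\alpha$-homogeneous and not identically zero. We conclude by dividing by a constant.
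\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: class}]
For $k=1$, (G) is the gradient estimate for harmonic functions. For $N=2$ it follows from \cite{Mo,Ni}, or from Proposition \ref{prop: row} after dividing the equation by $a_{22}$. For $(N,k)=(3,2)$ it follows from Lemma \ref{lem: strong}.

Theorem \ref{thm: three} and Lemma \ref{lem: four} show that (G) is false for $(N,k)=(3,3)$ and for $(N,k)=(4,2)$, since otherwise the limit functions would be Lipschitz continuous in $B_{1/2}$. A counterexample for $(N,k)$ is also one for $(N,k+1)$. It gives one for $(N+1,k)$ if we add a dummy variable and replace $A_i$ by $\diag(A_i,1)$. This covers all the remaining pairs.
\end{proof}

\section{A Liouville-type theorem for the Bellman equation}\label{sec: liou}

We use two known estimates for solutions of \eqref{bell} in a ball $B_R$. The first is the Evans--Krylov theorem \cite[Theorem 6.6]{CC}, by which $v$ is of class $C^2$ and
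\begin{equation}\label{ek}
\|D^2v\|_{L^\infty(B_{R/2})}\le CR^{-2}\|v\|_{L^\infty(B_R)}.
\end{equation}
The second is \cite[Theorem 1.2]{CDS}, which holds in dimension two and reads, after scaling,
\begin{equation}\label{cds}
[D^2v]_{C^{0,1}(B_{R/2})}\le CR^{-3}\|v\|_{L^\infty(B_R)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: liou}]
Dividing $A_2$ by $\lambda_2$ does not change the solutions of \eqref{bell}, and a rotation of the $(x_1,x_3)$-plane preserves the evenness in $x_2$. So we can assume that $A_1$ and $A_2$ are the two matrices in \eqref{form}. By \eqref{ek}, $|D^2v(x)|=o(|x|)$ at infinity.

We fix $h>0$, and consider
\[
z(x)=v(x+he_2)-v(x-he_2).
\]
This function is $C^2$ and odd in $x_2$, and $|\nabla z(x)|=o(|x|)$. If the maximum in \eqref{bell} is attained by $L_i$ at $x+he_2$ and by $L_j$ at $x-he_2$, then $L_jz(x)\le0\le L_iz(x)$. Therefore $\tr(aD^2z)=0$, where $a(x)$ is a measurable convex combination of $A_1$ and $A_2$. This matrix satisfies \eqref{row}, and in addition $a_{12}=0$. By \eqref{div}, the $C^1$ function $\zeta=\pa_1z$ is a weak solution of
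\begin{equation}\label{zeta}
\pa_1\big(a_{11}\pa_1\zeta+2a_{13}\pa_3\zeta\big)+\pa_{22}\zeta+\pa_{33}\zeta=0\qquad\text{in }\R^3.
\end{equation}
Moreover $\zeta=0$ on $\{x_2=0\}$, and $\zeta(x)=o(|x|)$.

We claim that $\zeta\equiv0$. To see this, we regard $x_2>0$ as the modulus of a variable $Y\in\R^3$, and define on $\R^5\setminus\{Y=0\}$
\[
\omega(x_1,Y,x_3)=\frac{\zeta(x_1,|Y|,x_3)}{|Y|},\qquad\tilde a(x_1,Y,x_3)=a(x_1,|Y|,x_3).
\]
We divide \eqref{zeta} by $x_2$, and use the identity $x_2^{-1}\pa_{22}\zeta=x_2^{-2}\pa_2\big(x_2^2\,\pa_2(\zeta/x_2)\big)$. This gives the weak formulation of
\begin{equation}\label{omega}
\pa_1\big(\tilde a_{11}\pa_1\omega+2\tilde a_{13}\pa_3\omega\big)+\Delta_Y\omega+\pa_{33}\omega=0\qquad\text{in }\R^5\setminus\{Y=0\}
\end{equation}
for test functions which are radial in $Y$. By averaging over the rotations of $Y$, it holds for all test functions. Since $\zeta$ is $C^1$ and vanishes on $\{x_2=0\}$, on bounded sets we have $|\omega|\le C$ and $|\nabla\omega|\le C/|Y|$. Thus $\omega\in H^1_{\loc}(\R^5)$. The set $\{Y=0\}$ has codimension three, and hence zero capacity, so that \eqref{omega} holds weakly in the whole of $\R^5$. The equation is uniformly elliptic, and the local boundedness estimate \cite[Theorem 8.17]{GT} yields
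\[
\sup_{B_{R/2}\subset\R^5}\omega^2\le\frac C{R^5}\int_{B_R\subset\R^5}\omega^2=\frac{4\pi C}{R^5}\int_{B_R\cap\{x_2>0\}\subset\R^3}\zeta^2\le\frac{C'}{R^2}\sup_{B_R\subset\R^3}\zeta^2.
\]
The right hand side tends to $0$ as $R\to+\infty$, and the claim follows.

Consequently $z$ does not depend on $x_1$, and its equation reduces to $\pa_{22}z+\pa_{33}z=0$. As $|\nabla z|=o(|x|)$, the function $z$ is affine. Being odd in $x_2$, it is a multiple of $x_2$. Dividing by $2h$ and letting $h\to0^+$, we deduce that $\pa_2v=2\gamma x_2$ for some $\gamma\in\R$. Hence
\[
v(x)=\gamma\,(x_2^2-x_3^2)+V(x_1,x_3).
\]
By \eqref{form}, both operators annihilate $x_2^2-x_3^2$. So $V$ is an entire solution of a Bellman equation with two operators in the plane, and $V=o(|x|^3)$. Letting $R\to+\infty$ in \eqref{cds}, we conclude that $D^2V$ is constant.
\end{proof}

\begin{remark}
The growth assumption is optimal. In the coordinates \eqref{form}, the cubic $x_3^3-3x_2^2x_3$ is even in $x_2$ and is annihilated by both operators.
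\end{remark}

\end{document}
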